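\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,esint}
\usepackage[T1]{fontenc}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\V}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\rr}{\varrho}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\one}{\mathbf 1}
\newcommand{\dx}{\,dx}
\newcommand{\dy}{\,dy}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\cof}{cof}

\title{Sharp interpolative gap bounds for nonautonomous integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{49N60, 35J60, 35J70}
\keywords{Regularity, nonautonomous functionals, $(p,q)$-growth, Lavrentiev phenomenon}

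\begin{document}

\begin{abstract}
We determine when H\"older continuous minimizers of vectorial integrals with $(p,q)$-growth belong to $W^{1,q}$. For $C^{0,\alpha}$ coefficients and $C^{0,\gamma}$ minimizers, this holds if $q<p+\alpha/(1-\gamma)$ or $q/p\le 1+\alpha/n$, and there are counterexamples for all other exponents. Nothing is assumed on the Lavrentiev gap. In the scalar case we prove local Lipschitz continuity for $q<p+\alpha\max\{1/(1-\gamma),(p-1)/(n-1)\}$, and this threshold is optimal as well.
\end{abstract}

\maketitle

\section{Introduction}
We study the gradient integrability of minimizers of
\begin{equation}\label{genF}
\F(w,\Omega):=\int_\Omega F(x,Dw)\dx ,
\end{equation}
where $\Omega\subset\R^n$ is open, $n\ge2$, $N\ge1$, and $F\colon\Omega\times\R^{N\times n}\to[0,\infty)$ is a Carath\'eodory function.

\begin{definition}
We call $u\in W^{1,1}_{\loc}(\Omega,\R^N)$ a minimizer if $\F(u,U)<\infty$ and $\F(u,U)\le\F(u+\varphi,U)$ for all open $U\Subset\Omega$ and all $\varphi\in W^{1,1}_0(U,\R^N)$.
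\end{definition}

The integrand will have $(p,q)$-growth in the sense of Marcellini \cite{M1,M2}, and will be $\alpha$-H\"older continuous in $x$. Minimizers then start out in $W^{1,p}$, and the first question is whether they reach $W^{1,q}$. The answer is well understood for Zhikov's double phase integrand \cite{Z}
\begin{equation}\label{dp}
|z|^p+a(x)|z|^q,\qquad 0\le a\in C^{0,\alpha}(\Omega).
\end{equation}
Its scalar minimizers are regular if $q/p\le1+\alpha/n$. The weaker bound $q\le p+\alpha$ suffices for bounded minimizers, and
\begin{equation}\label{gap}
q<p+\frac{\alpha}{1-\gamma}
\end{equation}
suffices for minimizers of class $C^{0,\gamma}$; see \cite{CM,BCM}. H\"ast\"o and Ok \cite{HO} recently added the range $n<p<q<p+\alpha(p-1)/(n-1)$. Counterexamples based on the Lavrentiev phenomenon are in \cite{ELM,FMM,BDS}.

Much less is known without the structure \eqref{dp}. Esposito, Leonetti and Mingione \cite{ELM} obtained $W^{1,q}$-regularity for $q/p<1+\alpha/n$, provided that a Lavrentiev gap functional vanishes at the minimizer; see \cite{DM20} for bounded minimizers. De Filippis and Mingione \cite[Theorem 1]{DM21} treated $C^{0,\gamma}$ minimizers with $0<\gamma<1$. Again assuming a vanishing gap, they proved that $Du\in L^{\mathfrak q}_{\loc}$ when
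\begin{equation}\label{old}
q\le\mathfrak q<p+\min\Big\{1,\frac p2\Big\}\,\frac{\min\{\alpha,2\gamma\}}{1-\gamma}.
\end{equation}
Grimaldi and Ipocoana \cite{GI} extended this to Besov coefficients, with the same two restrictions.

For $N=1$, and under two-sided bounds on $\partial_{zz}F$, the strongest general results we know are those of \cite{DM25}. There $Du$ is shown to be H\"older continuous if $q/p<1+\alpha/n$. For bounded minimizers with $p\le n$ and $q<p+\alpha\min\{1,p/2\}$, it is shown to have all finite integrability exponents. Both statements concern relaxed minimizers, or minimizers with vanishing gap.

Here we replace the bound on $q$ in \eqref{old} by \eqref{gap}, remove the hypothesis on the Lavrentiev gap, and show that the outcome is optimal.

\subsection{Statements of the results}
Our assumptions are those of \cite{DM21}. The function $F(x,\cdot)$ is of class $C^1$, and
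\begin{equation}\label{assF}
\begin{cases}
\nu|z|^p\le F(x,z)\le L(|z|^q+1),\\[2pt]
(\partial_zF(x,z_1)-\partial_zF(x,z_2))\cdot(z_1-z_2)\ge\nu(|z_1|^2+|z_2|^2+\mu^2)^{\frac{p-2}2}|z_1-z_2|^2,\\[2pt]
|\partial_zF(x,z)-\partial_zF(y,z)|\le L|x-y|^\alpha(|z|^{q-1}+1)
\end{cases}
\end{equation}
for all $x,y\in\Omega$ and $z,z_1,z_2\in\R^{N\times n}$. Here $1<p\le q$, $0<\alpha\le1$, $0\le\mu\le1$ and $0<\nu\le1\le L$. We allow $\gamma=0$: in this case $C^{0,\gamma}$ means $L^\infty$, and the seminorm $[u]_{0,\gamma;B}$ is the oscillation of $u$ on $B$.

\begin{theorem}\label{t1}
Let $0\le\gamma<1$ and assume \eqref{assF} and \eqref{gap}. Let $u$ be a minimizer of \eqref{genF} with $[u]_{0,\gamma;B_r}<\infty$, where $B_r\Subset\Omega$ and $r\le1$. If
\begin{equation}\label{range}
q\le\mathfrak q<p+\min\Big\{2,\frac p{p-1}\Big\}\,\frac{\alpha}{1-\gamma},
\end{equation}
then, for every concentric ball $B_\rr\Subset B_r$,
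\begin{equation}\label{est}
\|Du\|_{L^{\mathfrak q}(B_\rr)}\le c\left(\frac{\F(u,B_r)+[u]_{0,\gamma;B_r}+1}{r-\rr}\right)^{\kappa}.
\end{equation}
The constants $c,\kappa$ depend only on $n,N,p,q,\nu,L,\alpha,\gamma,\mathfrak q$.
\end{theorem}

The gap hypothesis of \cite{DM21} includes the finiteness of $[u]_{0,\gamma;B_r}$, so Theorem \ref{t1} contains the main theorem of that paper. The hypothesis itself becomes a consequence, since a $W^{1,q}$ map is approximated in energy by its mollifications. Note also that the range \eqref{range} is larger than \eqref{old} for every choice of the parameters.

The same method covers minimizers with no a priori regularity, up to and including the borderline.

\begin{theorem}\label{t2}
Assume \eqref{assF} and $q/p\le1+\alpha/n$. Then every minimizer of \eqref{genF} belongs to $W^{1,q}_{\loc}(\Omega,\R^N)$.
\end{theorem}

Scalar minimizers are Lipschitz, and no upper bound on $\partial_{zz}F$ is needed for this.

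\begin{theorem}\label{t3}
Let $N=1$, assume \eqref{assF}, and let $u$ be a minimizer of \eqref{genF}.
\begin{enumerate}
\item[(i)] If $u\in C^{0,\gamma}_{\loc}(\Omega)$, $0\le\gamma<1$, and
\begin{equation}\label{gaps}
q<p+\alpha\max\Big\{\frac1{1-\gamma},\frac{p-1}{n-1}\Big\},
\end{equation}
then $u$ is locally Lipschitz, and \eqref{est} holds with $\mathfrak q=\infty$.
\item[(ii)] If $q/p\le1+\alpha/n$, then $u$ is locally Lipschitz.
\end{enumerate}
\end{theorem}

Thus bounded scalar minimizers are Lipschitz for $q<p+\alpha$. When $p>n$, all scalar minimizers are Lipschitz for $q<p+\alpha(p-1)/(n-1)$. These ranges go beyond the Lipschitz range of \cite{DM25} when $p<n$ and $p>n$, respectively. We turn to the counterexamples.

\begin{theorem}\label{t4}
Let $n\ge2$, $N\ge1$, $1<p<t$, and let
\[
\sigma>\frac pn\quad\text{if }N\ge2,\qquad \sigma>\max\Big\{1,\frac{p-1}{n-1}\Big\}\quad\text{if }N=1 .
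\]
On $Q=(-1/2,1/2)^n$ there are an integrand $F$ and a minimizer $u$ such that:
\begin{enumerate}
\item[(i)] for every $\alpha\in(0,1]$, \eqref{assF} holds with $\mu=0$ and $q=p+\alpha\sigma$;
\item[(ii)] $F(x,z)\le L|z|^p$, and $|\partial_{zz}F(x,z)|\le L|z|^{p-2}$ for $z\ne0$;
\item[(iii)] $u\notin W^{1,t}_{\loc}(Q,\R^N)$;
\item[(iv)] if $\sigma\ge1$, then $u\in C^{0,\gamma}(Q,\R^N)$ with $\gamma=1-1/\sigma$.
\end{enumerate}
\end{theorem}

By (ii), these functionals are uniformly elliptic and have no Lavrentiev gap. The ratio $L/\nu$ depends on $t$. Combining the theorems, we get a complete answer in the vectorial case.

\begin{corollary}\label{c1}
Fix $n,N\ge2$, $1<p\le q$, $0<\alpha\le1$ and $0\le\gamma<1$. Consider all the integrands satisfying \eqref{assF} for some $\nu,L,\mu$.
\begin{enumerate}
\item[(i)] All their $C^{0,\gamma}_{\loc}$ minimizers belong to $W^{1,q}_{\loc}$ if and only if
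\[
q<p+\frac\alpha{1-\gamma}\qquad\text{or}\qquad\frac qp\le1+\frac\alpha n .
\]
\item[(ii)] All their minimizers belong to $W^{1,q}_{\loc}$ if and only if $q/p\le1+\alpha/n$.
\end{enumerate}
\end{corollary}

\begin{remark}\label{r1}
For $N=1$, even $W^{1,q}$-regularity fails in general when $q$ exceeds the right-hand side of \eqref{gaps}. It also fails at equality if $\gamma>\max\{0,(p-n)/(p-1)\}$. For the remaining values of $\gamma$, the case of equality is covered by Theorem \ref{t3}(ii) when $p=n$, and we leave it open when $p\ne n$. We also do not know whether the upper bound for $\mathfrak q$ in \eqref{range} is optimal when $N\ge2$.
\end{remark}

\subsection{Novelties and techniques}
In \cite{DM21} the minimizer is approximated by solutions of penalized nonlocal problems. The approximation requires the gap hypothesis, and the penalization produces the term $2\gamma$ in \eqref{old}. We use no approximating problems. Instead, we compare $u$ with its averages $u_\eps$. Strict convexity leaves a positive remainder in Jensen's inequality, and minimality makes this remainder small. Since $|Du_\eps|\lesssim\eps^{\gamma-1}$, the remainder controls the energy of $u$ on the set where $|Du|\gg\eps^{\gamma-1}$. On that set it is comparable to $|Du|^p$ for every $p>1$, which removes the factor $p/2$.

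Some ingredients of this argument have a history. The balance between $\eps^\alpha$ and $|Du_\eps|^{q-p}$ underlies the approximation results in \cite{Z,ELM,BCM}; see \cite{H,KRS,BBCLM,HO} for more general criteria excluding a Lavrentiev gap. Localized convex combinations were used as competitors by Savar\'e \cite{Sa}. Convolution arguments for the differentiability of autonomous minimizers appear in \cite{CKP}.

For $N=1$ we first reach all finite exponents by a Moser iteration on second differences. This follows \cite{BLS,DM25}, with an interpolation that loses nothing when $p<2$. The Lipschitz bound then comes from an elementary observation. A difference quotient of step $2h$ is the mean of two quotients of step $h$, so the set where the latter exceed the supremum of the former is disjoint from its own translate by $h$. This gives a Poincar\'e inequality with constant $|h|$, and lets us compare the two suprema. The H\"older exponent $(p-n)/(p-1)$ behind \eqref{gaps} is the one found in \cite{BDS,HO}.

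In Theorem \ref{t4} we prescribe a gradient and a divergence-free stress, and then fit an integrand to them. For linear systems this device goes back to Sou\v cek \cite{So}. The map is self-similar, and is a fractal relative of Meyers' example \cite{Me}; compare also the Cantor constructions of \cite{FMM,BDS}.

\section{Preliminaries}
\subsection{Notation}
The letter $c\ge1$ denotes a constant that may change from line to line. It depends only on $n,N,p,q,\nu,L,\alpha,\gamma$ and on the exponents in the statement being proved. Balls written without a center are concentric. We put $\tau_hw(x):=w(x+h)-w(x)$, and recall that
\begin{equation}\label{dq}
\|\tau_hw\|_{L^m(B_\rr)}\le|h|\,\|Dw\|_{L^m(B_{\rr+|h|})},\qquad m\ge1 .
\end{equation}
Primes on exponents denote H\"older conjugates. In Sections 2 and 3 we abbreviate
\[
\delta:=q-p,\qquad\sigma:=\frac1{1-\gamma},\qquad P:=\max\{2,p\},
\]
\[
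\V(z_1,z_2):=(|z_1|^2+|z_2|^2+\mu^2)^{\frac{p-2}2}|z_1-z_2|^2 .
\]
Thus \eqref{gap} reads $\delta<\alpha\sigma$, and \eqref{range} reads $q\le\mathfrak q<p+P'\alpha\sigma$.

We make two harmless reductions. First, \eqref{assF} persists, with $2L$ in place of $L$, when $q$ is increased. So we assume $\delta>0$. Second, replacing $F$ by $F(x,z)-F(x,0)+L$ preserves the minimizers and \eqref{assF}, again with $2L$, and changes $\F(u,B)$ by at most $L|B|$. So we assume that $F(\cdot,0)$ is constant.

\subsection{Convexity and interpolation inequalities}
\begin{lemma}
For all $x,y\in\Omega$ and $z,w\in\R^{N\times n}$,
\begin{gather}
|\partial_zF(x,z)|\le c(1+|z|)^{q-1},\qquad|F(x,z)-F(y,z)|\le c|x-y|^\alpha(1+|z|)^q,\label{grow}\\
F(x,w)\ge F(x,z)+\partial_zF(x,z)\cdot(w-z)+c^{-1}\V(w,z),\label{conv}\\
|w-z|^P\le c(1+|w|+|z|)^{P-p}\V(w,z).\label{VP}
\end{gather}
\end{lemma}
\begin{proof}
The first bound holds for every nonnegative convex function with $q$-growth. The second follows by integrating \eqref{assF}$_3$ along the segment $[0,z]$. Next, let $z_\tau=z+\tau(w-z)$. By \eqref{assF}$_2$,
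\[
F(x,w)-F(x,z)-\partial_zF(x,z)\cdot(w-z)\ge\nu|w-z|^2\int_{1/2}^1\tau(|z|^2+|z_\tau|^2+\mu^2)^{\frac{p-2}2}\,d\tau .
\]
For $1/2\le\tau\le1$ the quantities $|z|+|z_\tau|$ and $|z|+|w|$ are comparable, which gives \eqref{conv}. Finally, \eqref{VP} is immediate from the definition of $\V$.
\end{proof}

The next lemma is an elementary inequality of Gagliardo--Nirenberg type.

\begin{lemma}\label{GN}
Let $r\le1$, $0<s_0\le(r-\rr)/4$, $m\ge1$ and $\beta>0$. Suppose that $w\in W^{1,1}(B_r,\R^N)$ satisfies $[w]_{0,\gamma;B_r}\le H$ and
\[
\|\tau_h\tau_hw\|_{L^m(B_\rr)}\le S|h|^{1+\beta}\qquad\text{for }|h|\le s_0 .
\]
If $m\le T<m(1+\beta\sigma)$, then $\|Dw\|_{L^T(B_\rr)}\le c(S+H)/s_0$.
\end{lemma}
\begin{proof}
Fix a unit vector $e$, and let $s_j=2^{-j}s_0$ and $w_j=\tau_{s_je}w/s_j$. With $s=s_{j+1}$ and $h=se$ we have $w_j-w_{j+1}=\tau_h\tau_hw/(2s)$. On $B_\rr$ this function is bounded by $Ss^\beta$ in $L^m$, and by $Hs^{-1/\sigma}$ in $L^\infty$. Hence
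\[
\|w_j-w_{j+1}\|_{L^T(B_\rr)}\le(S+H)\,s_{j+1}^{[\beta m-(T-m)/\sigma]/T},
\]
and the exponent is positive. Sum over $j$, using that $|w_0|\le H/s_0$ and that $w_j\to\partial_ew$ in $L^1(B_\rr)$.
\end{proof}

We also need two standard iteration lemmas, \cite[Lemma 7.1]{G} and \cite[Chapter II, Lemma B.1]{KS}.

\begin{lemma}\label{iter}
Let $C,\epsilon>0$ and $b>1$.
\begin{enumerate}
\item[(i)] If $0\le J_{i+1}\le Cb^iJ_i^{1+\epsilon}$ for all $i\ge0$, and $J_0$ is small in terms of $C,b,\epsilon$, then $J_i\to0$.
\item[(ii)] Let $\phi\ge0$ be nonincreasing, with $(k'-k)\phi(k')\le C\phi(k)^{1+\epsilon}$ for all $k'>k\ge k_0$. Then $\phi$ vanishes at $k_0+c(\epsilon)C\phi(k_0)^\epsilon$.
\end{enumerate}
\end{lemma}

\section{Proof of Theorems \ref{t1}, \ref{t2} and \ref{t3}}
The argument has nine steps. Theorem \ref{t2} is proved in Step 3 and Theorem \ref{t1} in Step 5. Steps 6--9 deal with Theorem \ref{t3}. Throughout, $u$ is a minimizer, $B_r\Subset\Omega$ is a ball with $r\le1$, and
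\[
g:=1+|Du|,\qquad E:=\F(u,B_r)+1,\qquad\text{so that}\quad\int_{B_r}g^p\dx\le cE .
\]

\subsection{Step 1: Comparison with averages}
For $\lambda\ge1$ and $\rr\le r$ define
\[
\Phi(\lambda,\rr):=\int_{B_\rr\cap\{g>\lambda\}}g^p\dx,\qquad\Psi_\lambda(t):=\min\{t^q,\lambda^\delta t^p\}.
\]
The following estimate requires no relation between $q-p$ and $\alpha$.

\begin{proposition}\label{key}
Let $0<r_1<r_2\le r$, $d:=r_2-r_1$, $0<\eps\le d/8$ and $\lambda\ge1$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\osc_Bu\le\eps\lambda$ for every ball $B\subset B_{r_2}$ of radius $2\eps$;
\item[(b)] $q/p\le1+1/n$, and $\fint_Bg^p\dx\le\lambda^p$ for every such ball.
\end{enumerate}
Then, for some $c_*=c_*(n)\ge1$,
\begin{equation}\label{tail}
\Phi(c_*\lambda,r_1)\le\frac{c\,\eps^\alpha}d\,(E+I),\qquad\text{where}\quad I:=\int_{B_{r_2}}\Psi_\lambda(g)\dx .
\end{equation}
\end{proposition}

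\begin{proof}
For $x\in B':=B_{r_1+d/2}$ we have $B_{2\eps}(x)\subset B_{r_2}$. Put
\[
u_\eps(x):=\fint_{B_\eps(x)}u\dy,\qquad z(x):=Du_\eps(x)=\fint_{B_\eps(x)}Du\dy,
\]
\[
b:=1+|z|,\qquad f:=\frac{|u-u_\eps|}\eps .
\]
Let $k_0$ and $k_1$ be the multiples of $\one_{\{|y|<\eps\}}$ and $|y|^{1-n}\one_{\{|y|<\eps\}}$ with unit integral. Almost everywhere in $B'$,
\begin{equation}\label{pw}
b\le k_0*g,\qquad f\le c\,k_1*g,\qquad b\le c(n)\lambda .
\end{equation}
The second bound is the usual Riesz potential estimate. The third follows from the divergence theorem in case (a), and from H\"older's inequality in case (b).

\emph{The error terms.} We claim that
\begin{equation}\label{err}
\int_{B'}\big(b^{q-1}\,k_0*g+f^q\big)\dx\le cI .
\end{equation}
Split $g=g_1+g_2$ with $g_1=g\one_{\{g\le\lambda\}}$, so that $I=\int_{B_{r_2}}(g_1^q+\lambda^\delta g_2^p)\dx$. The function $\Psi_\lambda$ is increasing and $\Psi_\lambda(2t)\le2^q\Psi_\lambda(t)$. Therefore Jensen's inequality gives, for $i=0,1$,
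\[
\int_{B'}\Psi_\lambda(k_i*g)\dx\le c\int_{B'}\big[(k_i*g_1)^q+\lambda^\delta(k_i*g_2)^p\big]\dx\le cI .
\]
Since $\min\{\lambda,t\}^{q-1}t\le\Psi_\lambda(t)$, \eqref{pw} implies $b^{q-1}k_0*g\le c\Psi_\lambda(k_0*g)$. In case (a) we have $f\le\lambda$, and in the same way $f^q\le c\Psi_\lambda(k_1*g)$. This proves \eqref{err} in case (a).

In case (b), we use $\int_{B'}(k_1*g_1)^q\dx\le I$, and it remains to estimate $k_1*g_2$. As $1/p-1/q<1/n$, Young's convolution inequality gives, for $x\in B'$,
\[
\fint_{B_\eps(x)}(k_1*g_2)^q\dy\le c\Big(\fint_{B_{2\eps}(x)}g_2^p\dy\Big)^{q/p}\le c\lambda^\delta\fint_{B_{2\eps}(x)}g_2^p\dy .
\]
Summing over a maximal $\eps$-separated set of centers in $B'$ completes the proof of \eqref{err}.

\emph{Minimality.} Let $\eta=\zeta^q$, where $\one_{B_{r_1+d/4}}\le\zeta\le\one_{B'}$ and $|D\zeta|\le4/d$. We compare $u$ with $w=u+\eta(u_\eps-u)$. On $\{\eta>0\}$,
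\[
Dw=(1-\eta)Du+\eta(z+e),\qquad e:=(u_\eps-u)\otimes\frac{D\eta}\eta .
\]
Here $\eta|e|\le c\eps f/d$ and $\eta|e|^q\le c(\eps f/d)^q$. Convexity, \eqref{grow} and Young's inequality yield
\[
F(x,Dw)\le(1-\eta)F(x,Du)+\eta F(x,z)+\frac{c\eps}d(b^q+f^q).
\]
By minimality, \eqref{pw} and \eqref{err},
\begin{equation}\label{mini}
\int\eta F(x,Du)\dx\le\int\eta F(x,z)\dx+\frac{c\eps}dI .
\end{equation}

\emph{Jensen's inequality with remainder.} Fix $x\in B'$ and write $z=z(x)$, $b=b(x)$. For $y\in B_\eps(x)$, apply \eqref{conv} at the point $y$. Then replace $y$ by $x$ in $F(y,z)$ and $\partial_zF(y,z)$, using \eqref{grow} and \eqref{assF}$_3$. We find
\begin{align*}
F(y,Du(y))&\ge F(x,z)+\partial_zF(x,z)\cdot(Du(y)-z)\\
&\qquad+c^{-1}\V(Du(y),z)-c\eps^\alpha b^{q-1}(b+g(y)).
\end{align*}
The linear term has zero mean over $B_\eps(x)$. We average in $y$, multiply by $\eta(x)$ and integrate in $x$. By \eqref{err},
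\[
\int\eta F(x,z)\dx+\frac Xc\le\int(k_0*\eta)F(y,Du)\dy+c\eps^\alpha I,
\]
where
\[
X:=\int\eta(x)\fint_{B_\eps(x)}\V(Du(y),z(x))\dy\dx .
\]
Now add \eqref{mini}. Since $|k_0*\eta-\eta|\le c\eps/d$, we obtain $X\le c\eps^\alpha d^{-1}(E+I)$.

It remains to bound $X$ from below. By \eqref{pw} we can choose $c_*$ so that $g(y)>c_*\lambda$ implies $|Du(y)|\ge2b(x)$ for all $x\in B'$. For such $y$ we have $\V(Du(y),z(x))\ge g(y)^p/c$. If $y\in B_{r_1}$, then $\eta=1$ on $B_\eps(y)$. Hence Fubini's theorem gives $\Phi(c_*\lambda,r_1)\le cX$.
\end{proof}

\subsection{Step 2: From $W^{1,p}$ to $W^{1,q}$}
Assume the hypotheses of Theorem \ref{t1} and let $H:=[u]_{0,\gamma;B_r}+1$. We shall write $X\preceq Y$ if, for every $0<\rr<r$,
\[
X\le c\Big(\frac{E+H}{r-\rr}\Big)^\kappa Y,
\]
where $\kappa$ has the same dependencies as $c$. If a vector $h$ is involved, this is required for $0<|h|\le(r-\rr)/c$. We put $\rr':=(r+\rr)/2$. Since $r-\rr'=(r-\rr)/2$, an estimate of this form on $B_\rr$ is also available on $B_{\rr'}$. Call $T\ge p$ \emph{admissible} if $\|g\|_{L^T(B_\rr)}\preceq1$. The exponent $p$ is admissible, and Theorem \ref{t1} says that $\mathfrak q$ is.

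By the layer cake formula, if $\Phi(\lambda,\rr)\le A\lambda^{-a}$ for all $\lambda\ge\lambda_0\ge1$, then
\begin{equation}\label{cake}
\int_{B_\rr}g^T\dx\le c\lambda_0^{T-p}E+cA\qquad\text{for }p\le T<p+a .
\end{equation}

Let $T\in[p,q]$ be admissible. For $\lambda\ge4H(16/(r-\rr))^{1/\sigma}$, condition (a) holds with $r_1=\rr$, $r_2=\rr'$ and $\eps=(4H/\lambda)^\sigma$. Since $\Psi_\lambda(t)\le\lambda^{q-T}t^T$, estimate \eqref{tail} gives
\[
\Phi(c_*\lambda,\rr)\preceq\lambda^{-\alpha\sigma+q-T}.
\]
By \eqref{cake}, every exponent in $[p,T+\alpha\sigma-\delta)$ is admissible. As $\alpha\sigma-\delta>0$, finitely many repetitions show that $q$ is admissible.

\subsection{Step 3: Proof of Theorem \ref{t2}}
We may assume $\delta=\alpha p/n$. At this exponent the iteration of Step 2 gains nothing, so we first produce a small amount of higher integrability.

Let $r_1<r_2\le r$ and $d=r_2-r_1$. Suppose that $\Phi(\Lambda,r_2)\le Y$ for some $\Lambda\ge1$ and $Y\in(0,1)$. Define $\lambda$ and $\eps$ by
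\[
\lambda=2\Lambda Y^{-1/\delta},\qquad|B_{2\eps}|\,\lambda^p=2Y .
\]
On balls $B\subset B_{r_2}$ of radius $2\eps$ we have $\fint_Bg^p\dx\le\Lambda^p+\lambda^p/2\le\lambda^p$, so (b) holds. Moreover,
\[
\eps\le cY^{1/n},\qquad\eps^\alpha\lambda^\delta\le cY^{\alpha/n},\qquad E+I\le c\Lambda^\delta E+\lambda^\delta Y\le c\lambda^\delta YE .
\]
Thus \eqref{tail} gives $\Phi(c_*\lambda,r_1)\le cEd^{-1}Y^{1+\alpha/n}$, provided $\eps\le d/8$. With $\theta:=\alpha/(2n)$ and a suitable constant $c_1$, we conclude that
\begin{equation}\label{super}
c_1EY^\theta\le d\quad\Longrightarrow\quad\Phi(2c_*\Lambda Y^{-1/\delta},r_1)\le Y^{1+\theta}.
\end{equation}

Fix $\rr<r$ and set
\[
\rr_j=\rr+2^{-j}(r-\rr),\qquad Y_{j+1}=Y_j^{1+\theta},\qquad\Lambda_{j+1}=2c_*\Lambda_jY_j^{-1/\delta}.
\]
Since $Y_j\le Y_0^{1+j\theta}$, we can pick $Y_0\in(0,1)$ so small that $c_1EY_j^\theta\le\rr_j-\rr_{j+1}$ for all $j$. Then we pick $\Lambda_0\ge1$ with $\Phi(\Lambda_0,r)\le Y_0$. By \eqref{super} and induction, $\Phi(\Lambda_j,\rr_j)\le Y_j$ for all $j$.

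The numbers $\log(1/Y_j)$ form an increasing geometric sequence. Hence $\Lambda_{j+1}\le Y_j^{-C}$ for some $C$ independent of $j$. For $\Lambda_j\le\lambda\le\Lambda_{j+1}$ we get $\Phi(\lambda,\rr)\le Y_j\le\lambda^{-1/C}$. By \eqref{cake}, $g\in L^t(B_\rr)$ for some $t>p$.

After renaming the ball, we have $g\in L^t(B_r)$. By H\"older's inequality, (b) holds whenever $\lambda=4H\eps^{-n/t}$, where now $H:=\|g\|_{L^t(B_r)}+1$. We repeat Step 2 with (b) in place of (a) and $t/n$ in place of $\sigma$. Since $\alpha t/n>\delta$, this gives $g\in L^q_{\loc}(B_r)$, and Theorem \ref{t2} follows. \qed

\subsection{Step 4: The Euler--Lagrange system}
We return to the setting of Step 2. Let $\Sigma(x):=\partial_zF(x,Du(x))$, so that $|\Sigma|\le cg^{q-1}$. We now know that $u\in W^{1,q}_{\loc}(B_r)$. Therefore $\int\Sigma\cdot D\varphi\dx=0$ for every $\varphi\in W^{1,q}$ with compact support in $B_r$. For $0<|h|\le(r-\rr)/8$ we use the notation
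\[
s:=|h|,\quad v:=\tau_hu,\quad g_h:=g+g(\cdot+h),\quad\V_h:=\V(Du(\cdot+h),Du).
\]
Let $\tilde B:=B_{(3\rr+r)/4}$. Fix $\eta\in C_c^\infty(\tilde B)$ with $0\le\eta\le1$, $\eta=1$ on $B_\rr$, and $|D\eta|^2+|D^2\eta|\le c(r-\rr)^{-2}$. We have
\begin{equation}\label{EL}
\int\tau_h\Sigma\cdot D\varphi\dx=0\qquad\text{for all }\varphi\in W^{1,q}_0(\tilde B,\R^N).
\end{equation}
By \eqref{assF}$_{2,3}$,
\begin{equation}\label{mono}
\tau_h\Sigma\cdot Dv\ge\nu\V_h-cs^\alpha g_h^{q-1}|Dv|,\qquad|\tau_h\Sigma|\le cg_h^{q-1},\qquad|Dv|\le g_h .
\end{equation}
If $T\ge q$ is admissible, then \eqref{VP} and H\"older's inequality give, for every weight $W\ge0$,
\begin{equation}\label{hold}
\|W^{1/P}Dv\|_{L^m(B_\rr)}^P\preceq\int_{B_\rr}W\,\V_h\dx,\qquad m:=\frac{PT}{P+T-p}\in[p,T].
\end{equation}

\subsection{Step 5: Proof of Theorem \ref{t1}}
Let $T\ge q$ be admissible, and define $T_1\le T$ by $1/T_1=1-(q-1)/T$. Take $\varphi=\eta v$ in \eqref{EL}. By \eqref{dq}, the term containing $D\eta$ satisfies
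\[
\Big|\int\tau_h\Sigma\cdot(v\otimes D\eta)\dx\Big|=\Big|\int\Sigma\cdot\tau_{-h}(v\otimes D\eta)\dx\Big|\preceq s\|Dv\|_{L^{T_1}(\tilde B)}+s^2 .
\]
Together with \eqref{mono} and \eqref{hold}, this gives
\[
\|Dv\|_{L^m(B_\rr)}^P\preceq s^\alpha\|Dv\|_{L^{T_1}(\tilde B)}+s^2 .
\]
Put $\theta:=\min\{1,P(T-q)/(T-p)\}$. Since
\[
\frac1{T_1}-\frac1T=\frac{T-q}T,\qquad\frac1m-\frac1T=\frac{T-p}{PT},
\]
we have $1/T_1\ge\theta/m+(1-\theta)/T$. Interpolating, and using $\|Dv\|_{L^T(\tilde B)}\preceq1$, we arrive at
\[
\|Dv\|_{L^m(B_\rr)}^P\preceq s^\alpha\|Dv\|_{L^m(B_{\rr'})}^\theta+s^2 .
\]
Consequently, if $\|Dv\|_{L^m(B_\rr)}\preceq s^\beta$ for some $\beta\in[0,1]$, the same is true with $(\alpha+\theta\beta)/P$ in place of $\beta$. Starting from $\beta=0$, we reach in finitely many steps any $\beta$ smaller than the fixed point
\[
\beta_T:=\frac\alpha{P-\theta}=\frac\alpha P\min\Big\{P',\frac{T-p}\delta\Big\}\le1 .
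\]
By \eqref{dq}, $\|\tau_h\tau_hu\|_{L^m(B_\rr)}\preceq s^{1+\beta}$ for these $\beta$. Lemma \ref{GN} now shows that every exponent in $[p,\Gamma(T))$ is admissible, where
\[
\Gamma(T):=m(1+\beta_T\sigma)=T\,\frac{P+\alpha\sigma\min\{P',(T-p)/\delta\}}{P+T-p}.
\]
Since $\alpha\sigma>\delta$ and $\mathfrak q-p<P'\alpha\sigma$, the continuous function $\Gamma(T)-T$ has a positive minimum on $[q,\mathfrak q]$. Starting from $T=q$, we therefore reach $\mathfrak q$ in finitely many steps. \qed

\subsection{Step 6: All finite exponents for $N=1$}
In Steps 6 and 7 we assume $N=1$, in addition to the hypotheses of Theorem \ref{t1}. Let $T\ge q$ be admissible and put $t:=T-q$. As $v$ is bounded, we may take $\varphi=\eta|v/s|^tv$ in \eqref{EL}. By \eqref{mono},
\[
\int\eta|v/s|^t\V_h\dx\le cs^\alpha\int\eta|v/s|^tg_h^q\dx+cs\int|D\eta||v/s|^{t+1}g_h^{q-1}\dx\preceq s^\alpha .
\]
In the last inequality we used H\"older's inequality and $\|v/s\|_{L^T(\tilde B)}\preceq1$.

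Let $\omega:=|v/s|^{t/P}v/s$. Then $s|D\omega|=(1+t/P)|v/s|^{t/P}|Dv|$. So \eqref{hold}, with $W=|v/s|^t$, and \eqref{dq} give $\|\tau_h\omega\|_{L^m(B_\rr)}\preceq s^{\alpha/P}$. Since $|\tau_hv/s|^{1+t/P}\le c|\tau_h\omega|$, we get
\[
\|\tau_h\tau_hu\|_{L^{m(P+t)/P}(B_\rr)}\preceq s^{1+\alpha/(P+t)} .
\]
By Lemma \ref{GN}, the admissible exponents include all those below
\[
\frac{m(P+t+\alpha\sigma)}P=T+\frac{(\alpha\sigma-\delta)\,T}{P+T-p},
\]
and this number is at least $T+(\alpha\sigma-\delta)/2$. Hence every finite $T\ge p$ is admissible.

\subsection{Step 7: The Lipschitz estimate}
Fix $\rr<r$ and a unit vector $e$. For $j\ge0$ let
\[
s_j:=2^{-j}\,\frac{r-\rr}8,\qquad r_j:=\rr+2^{-j/4}\,\frac{r-\rr}4,
\]
\[
w_j:=\frac{\tau_{s_je}u}{s_j},\qquad M_j:=\sup_{B_{r_j}}w_j .
\]
Note that $B_{r_0}=\tilde B$. By Step 6 and Morrey's inequality, $C_0:=[u]_{0,3/4;B_{\rr'}}\preceq1$. In particular $|w_j|\le C_0s_j^{-1/4}$ on $\tilde B$. We claim that
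\begin{equation}\label{claim}
M_{j+1}-M_j\preceq s_{j+1}^\theta,\qquad\theta:=\frac\alpha{4P},
\end{equation}
with constants independent of $j$ and $e$. Once this is proved, summation gives $\sup_jM_j\preceq1$. Since $w_j\to\partial_eu$ in $L^1(B_\rr)$ and $e$ is arbitrary, we then obtain $\|Du\|_{L^\infty(B_\rr)}\preceq1$.

To prove \eqref{claim}, use the notation of Step 4 with $h=s_{j+1}e$, and write $w:=w_{j+1}=v/s$. Choose a radial Lipschitz function $\Theta\ge0$ such that
\[
\Theta=0\ \text{ on }B_{r_{j+1}},\qquad\Theta=2C_0s^{-1/4}\ \text{ outside }B_{(r_j+r_{j+1})/2},\qquad s|D\Theta|\preceq s^{1/2}.
\]
This is possible because $r_j-r_{j+1}\ge s^{1/4}(r-\rr)/c$. For $k\ge M_j$ define $y_k:=(w-\Theta-k)_+$ on $B_{r_j}$. This function has compact support in $B_{r_j}$, and we extend it by zero. Let $A_k:=\{y_k>0\}$.

\emph{A Poincar\'e inequality.} For $x\in B_{r_j}$ we have
\[
w(x)+w(x+h)=2w_j(x)\le2M_j .
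\]
If $y_k(x)>0$, then $w(x)>M_j$. Hence $w(x+h)<M_j$ and $y_k(x+h)=0$. It follows that $y_k\le|\tau_hy_k|$ on $\R^n$, and so $\|y_k\|_{L^1}\le s\|Dy_k\|_{L^1}$. On the other hand, Sobolev's inequality gives $\|y_k\|_{L^1}\le c|A_k|^{1/n}\|Dy_k\|_{L^1}$. A weighted geometric mean of the two bounds is
\begin{equation}\label{poinc}
\|y_k\|_{L^1}\le cs^{1-\theta}|A_k|^{\theta/n}\|Dy_k\|_{L^1}.
\end{equation}

\emph{An energy inequality.} Take $\varphi=sy_k$ in \eqref{EL}, so that $D\varphi=(Dv-sD\Theta)\one_{A_k}$. By \eqref{mono},
\[
\int_{A_k}\V_h\dx\preceq(s^\alpha+s^{1/2})\int_{A_k}g_h^q\dx\preceq s^{\alpha/2}\int_{A_k}g_h^q\dx .
\]
Since $(P-p)/(P-1)\le q$, \eqref{VP} and H\"older's inequality give
\[
\int_{A_k}|Dv|\dx\le c\Big(\int_{A_k}\V_h\dx\Big)^{1/P}\Big(\int_{A_k}g_h^q\dx\Big)^{1-1/P}\preceq s^{2\theta}\int_{A_k}g_h^q\dx .
\]
The exponent $2nq/\theta$ is admissible by Step 6. Therefore
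\begin{equation}\label{ener}
s\|Dy_k\|_{L^1}\le\int_{A_k}(|Dv|+s|D\Theta|)\dx\preceq s^{2\theta}|A_k|^{1-\theta/(2n)}.
\end{equation}

Combining \eqref{poinc} and \eqref{ener}, we find
\[
(k'-k)|A_{k'}|\le\|y_k\|_{L^1}\preceq s^\theta|A_k|^{1+\theta/(2n)}\qquad\text{for }k'>k\ge M_j .
\]
By Lemma \ref{iter}(ii), $|A_k|=0$ for some $k$ with $k-M_j\preceq s^\theta$. As $w$ is continuous and $\Theta=0$ on $B_{r_{j+1}}$, this proves \eqref{claim}. Theorem \ref{t3}(i) is thus established under \eqref{gap}.

\subsection{Step 8: The case $N=1$, $p>n$}
If \eqref{gaps} holds but \eqref{gap} does not, then $p>n$ and $\delta<\alpha/(1-\gamma_*)$, where $\gamma_*:=(p-n)/(p-1)$. To finish the proof of Theorem \ref{t3}(i), it suffices to show that
\begin{equation}\label{star}
[u]_{0,\gamma_*;B_\rr}\preceq1,
\end{equation}
and then to apply Step 7 on $B_{\rr'}$ with $\gamma_*$ in place of $\gamma$. For weak subsolutions, H\"older continuity with this exponent is proved in \cite{HO}. We do not yet know that $u$ solves an equation, so we argue from minimality.

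By Morrey's inequality, $u$ is continuous and $M:=2+\osc_{B_r}u\preceq1$. Fix $x_0\in B_\rr$ and $0<s\le(r-\rr)/2$, and let $\omega:=s+\osc_{B_s(x_0)}u\le M$. For $\xi\in\R^n$ with $|\xi|<1$, put
\[
U_\xi(x):=u(x)-u(x_0)-\xi\cdot(x-x_0),\qquad S_\xi:=\{x\in B_r:|U_\xi(x)|<\omega\}.
\]
Then $|U_\xi|\le M$ on $B_r$, and $B_s(x_0)\subset S_\xi$. For fixed $x$, the set of those $\xi$ with $x\in S_\xi$ has measure at most $c\omega/|x-x_0|$. Since $n\ge2$, Fubini's theorem provides a $\xi$ with $|S_\xi|\le c\omega$. We fix this $\xi$.

Let $\eta=\zeta^q/2$, where $\zeta\in C_c^\infty(B_r)$, $0\le\zeta\le1$, $\zeta=1$ on $B_{\rr'}$ and $|D\zeta|\le4/(r-\rr)$. Define
\[
\psi:=\max\{-\omega,\min\{U_\xi,\omega\}\}+\frac\omega MU_\xi,\qquad\chi:=\eta\Big(\one_{S_\xi}+\frac\omega M\Big).
\]
Then $|\psi|\le2\omega$ and $\eta\omega/M\le\chi\le1$. On $\{\eta>0\}$,
\[
D(u-\eta\psi)=(1-\chi)Du+\chi\Big(\xi-\frac{\psi D\eta}\chi\Big).
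\]
Minimality, convexity and \eqref{assF}$_1$ therefore give
\[
\int\chi F(x,Du)\dx\le c\int_{\{\eta>0\}}\big(\chi+\chi^{1-q}\omega^q|D\eta|^q\big)\dx\le c\omega+\frac{cM^{q-1}\omega}{(r-\rr)^q}\preceq\omega .
\]
Since $\chi\ge1/2$ on $B_s(x_0)$, Morrey's inequality yields
\[
\Big(\osc_{B_s(x_0)}u\Big)^p\le cs^{p-n}\int_{B_s(x_0)}|Du|^p\dx\preceq s^{p-n}\Big(s+\osc_{B_s(x_0)}u\Big).
\]
Hence $\osc_{B_s(x_0)}u\preceq s^{\gamma_*}$. Together with $M\preceq1$, this is \eqref{star}.

\subsection{Step 9: Proof of Theorem \ref{t3}(ii)}
We may assume $\delta=\alpha p/n$. If $p>n$, then $u$ is continuous and $p/n<(p-1)/(n-1)$, so part (i) applies. If $p=n$, Theorem \ref{t2} shows that $u\in C^{0,\gamma}_{\loc}$ for some $\gamma>0$. Then $\delta=\alpha<\alpha/(1-\gamma)$, and part (i) applies again.

If $p<n$, then $\delta<\alpha$, and it is enough to know that $u$ is locally bounded. We recall the standard argument. Compare $u$ with $u-\eta^q(u-k)_+$, where $\eta$ is a cut-off function. By convexity,
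\[
\int_{\{u>k\}}\eta^q|Du|^p\dx\le c\int_{\{u>k\}\cap\{\eta>0\}}\big(1+|D\eta|^q(u-k)^q\big)\dx .
\]
Let $k_i=k-2^{-i}$, $r_i=(1+2^{-i})r/2$ and $J_i=\int_{B_{r_i}}(u-k_i)_+^q\dx$. Since $q<np/(n-p)$, we can apply Sobolev's inequality to $\eta^{q/p}(u-k_{i+1})_+$, with $\eta$ a cut-off function between $B_{r_{i+1}}$ and $B_{r_i}$. This gives $J_{i+1}\le Cb^iJ_i^{q/p}$, with $C,b$ independent of $k$. As $J_0\to0$ when $k\to\infty$, Lemma \ref{iter}(i) shows that $u$ is bounded from above on $B_{r/2}$. The same argument applies to $-u$. \qed

\section{More on sharpness: proof of Theorem \ref{t4} and Corollary \ref{c1}}
In this section $\sigma$ and $t$ are as in Theorem \ref{t4}. For a large number $\Lambda>1$ we set
\[
\ell:=\Lambda^{-\sigma},\qquad\xi:=e_1\otimes e_1\in\R^{N\times n},\qquad\mathbb T:=\operatorname{diag}\big(\Lambda,\Lambda^{\frac{p-1}{n-1}},\dots,\Lambda^{\frac{p-1}{n-1}}\big)\in\R^{n\times n}.
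\]
Note that $\det\mathbb T=\Lambda^p$, and that the first row of $\cof\mathbb T$ is $\Lambda^{p-1}e_1$.

\subsection{Step 1: The basic cell}
\begin{lemma}\label{cell}
For all large $\Lambda$ there are cubes $Q_i=a_i+\ell Q$, $1\le i\le J$, with disjoint closures contained in $Q$, and smooth maps $u_0\colon\R^n\to\R^N$ and $\Sigma_0\colon\R^n\to\R^{N\times n}$, such that:
\begin{enumerate}
\item[(i)] $\dive\Sigma_0=0$ and $\Sigma_0\cdot Du_0>0$ everywhere;
\item[(ii)] $u_0-\xi x$ and $\Sigma_0-\xi$ have compact support in $Q$;
\item[(iii)] $Du_0=\Lambda\xi$ and $\Sigma_0=\Lambda^{p-1}\xi$ on each $Q_i$, and $u_0(a_i)=0$ if $N\ge2$;
\item[(iv)] the volume fraction $\theta:=J\ell^n$ satisfies $1/c(n)\le\theta\Lambda^p\le1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a smooth map $X\colon\R^n\to\R^n$, let $X^1$ be its first component and $\mathcal S[X]$ the first row of $\cof DX$. By Piola's identity and the cofactor expansion,
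\begin{equation}\label{piola}
\dive\mathcal S[X]=0,\qquad\mathcal S[X]\cdot DX^1=\det DX .
\end{equation}

\emph{The case $N=1$.} The box $3\ell\,\mathbb TQ$ has volume $3^n\ell^n\Lambda^p$. By the assumption on $\sigma$, all its sides tend to zero as $\Lambda\to\infty$. So we can place in $Q$ disjoint translates $a_i+3\ell\,\mathbb TQ$ of total volume at least $1/2$. This gives (iv). Let $\chi_i$ be a smooth function with compact support in the $i$-th box, equal to $1$ on $a_i+2\ell\,\mathbb TQ$. Let $X$ be the time-one flow of the vector field
\[
\sum_i\chi_i(x)\,(\log\mathbb T)(x-a_i).
\]
Then $\det DX>0$, and $X$ is the identity outside a compact subset of $Q$. The trajectory $a_i+\mathbb T^\tau y$, with $y\in\ell Q$ and $0\le\tau\le1$, stays in $\{\chi_i=1\}$. Hence $DX=\mathbb T$ on $Q_i$. We take $u_0=X^1$ and $\Sigma_0=\mathcal S[X]$.

\emph{The case $N\ge2$.} Let $R:=2\sqrt n\,\ell\Lambda^{p/n}$, which tends to zero because $\sigma>p/n$. Place in $Q$ at least $R^{-n}/c(n)$ disjoint closed balls $\bar B_{4R}(a_i)$. This gives (iv). Since $\Lambda^p(\sqrt n\,\ell)^n=(R/2)^n$, there is a smooth function $W>0$ on $[0,\infty)$ with
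\[
W=\Lambda^p\ \text{ on }[0,\sqrt n\,\ell],\qquad W=1\ \text{ on }[3R/4,\infty),\qquad(\rho^nW)'>0\ \text{ for }\rho>0 .
\]
Choose smooth $\phi,\psi\colon\R\to[0,1]$ with $\phi^n+\psi^n=1$, $\phi=1$ on $(-\infty,1/3]$ and $\psi=1$ on $[2/3,\infty)$. Let $\mathbb T_0:=\Lambda^{-p/n}\mathbb T$, so that $\det\mathbb T_0=1$.

We define two smooth maps $X_1,X_2\colon\R^n\to\R^n$. Outside the balls, $(X_1,X_2):=(x,0)$. In the $i$-th ball, with $y=x-a_i$, $\rho=|y|$ and $\tau=\rho/R$,
\[
(X_1,X_2):=\begin{cases}
\big(W(\rho)^{1/n}\mathbb T_0y,\ 0\big)&0\le\tau\le1,\\
\big(\phi(\tau-1)\mathbb T_0y,\ \psi(\tau-1)y\big)&1\le\tau\le2,\\
\big(\psi(\tau-2)a_i,\ y\big)&2\le\tau\le3,\\
\big(a_i+\psi(\tau-3)y,\ \phi(\tau-3)y\big)&3\le\tau\le4 .
\end{cases}
\]
The Jacobian of a map $y\mapsto f(\rho)y$ is $n^{-1}\rho^{1-n}(\rho^nf^n)'$. Therefore $\det DX_1+\det DX_2$ is positive for $\tau\le1$, and equals $1$ elsewhere. In the third shell we used that $DX_1$ has rank at most one. On $Q_i$ we have $X_1=\mathbb T(x-a_i)$ and $X_2=0$. We take $u_0=(X_1^1,X_2^1,0,\dots,0)$, and let $\Sigma_0$ have rows $\mathcal S[X_1],\mathcal S[X_2],0,\dots,0$. Properties (i)--(iii) follow from \eqref{piola}.
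\end{proof}

By (iv), we can fix $\Lambda$ so large that
\begin{equation}\label{theta}
\theta\Lambda^p<1\le\theta\Lambda^t .
\end{equation}
From now on constants may depend on the cell.

\subsection{Step 2: The self-similar map}
For words $I$ in the letters $1,\dots,J$, define $a_\emptyset=0$ and $a_{Ii}=a_I+\ell^{|I|}a_i$. Put
\[
Q_I:=a_I+\ell^{|I|}Q,\qquad R_I:=Q_I\setminus\bigcup_iQ_{Ii},\qquad y_I(x):=\frac{x-a_I}{\ell^{|I|}} .
\]
The cube $Q$ is the disjoint union of the sets $R_I$ and of the compact null set $\mathcal C:=\bigcap_k\bigcup_{|I|=k}Q_I$. With $\varphi:=u_0-\xi x$ and $\Xi:=\Sigma_0-\xi$, set
\[
u:=\xi x+\sum_{k\ge0}(\Lambda\ell)^k\sum_{|I|=k}\varphi\circ y_I,\qquad\Sigma:=\xi+\sum_{k\ge0}\Lambda^{(p-1)k}\sum_{|I|=k}\Xi\circ y_I .
\]
The terms of order $k$ are supported in a set of measure $\theta^k$. By \eqref{theta}, the two series converge in $W^{1,p}(Q)$ and $L^{p'}(Q)$, respectively, and $\dive\Sigma=0$. They are locally finite in $Q\setminus\mathcal C$, so $u$ and $\Sigma$ are smooth there. By Lemma \ref{cell}(iii) and induction on $k=|I|$,
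\begin{equation}\label{self}
Du=\Lambda^kDu_0\circ y_I,\qquad\Sigma=\Lambda^{(p-1)k}\Sigma_0\circ y_I\qquad\text{on }R_I .
\end{equation}
By Lemma \ref{cell}(i), $Du_0$ never vanishes. Hence
\[
\int_{\bigcup_iQ_i}|Du|^t\dx\ge\frac1c\sum_{k\ge1}(\theta\Lambda^t)^k=\infty,
\]
which is Theorem \ref{t4}(iii).

Let $\sigma>1$ and $\gamma=1-1/\sigma$, so that $\Lambda\ell=\ell^\gamma$. The term of order $k$ in $u$ is bounded by $c\ell^{k\gamma}$, and its gradient by $c\ell^{k(\gamma-1)}$. Therefore
\[
|u(x)-u(x')|\le c\sum_{k\ge0}\min\{\ell^{k\gamma},\ell^{k(\gamma-1)}|x-x'|\}\le c|x-x'|^\gamma .
\]
If $\sigma=1$, then $N\ge2$, and Lemma \ref{cell}(iii) gives $u_0=\xi y_i$ on $Q_i$. By induction, $u=u_0\circ y_I$ on $R_I$, so $u$ is bounded. This proves Theorem \ref{t4}(iv).

\subsection{Step 3: The integrand}
Fix a smooth convex function $\Upsilon$ on $\R$ with $\Upsilon=0$ on $(-\infty,1/2]$ and $\Upsilon'=1$ on $[1,\infty)$. For $\zeta,S\in\R^{N\times n}$ with $S\cdot\zeta>0$, define
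\[
\|z\|_{\zeta,S}^2:=\Big(\frac{S\cdot z}{S\cdot\zeta}\Big)^2+\frac{|z|^2|\zeta|^2-(z\cdot\zeta)^2}{|\zeta|^4},\qquad\mathcal G(\zeta,S,z):=(S\cdot\zeta)\,\Upsilon(\|z\|_{\zeta,S}).
\]
The first expression is a positive definite quadratic form in $z$. So $\mathcal G$ is smooth, nonnegative and convex in $z$. Moreover, for $a,b>0$,
\begin{equation}\label{G}
\partial_z\mathcal G(\zeta,S,\zeta)=S,\qquad\mathcal G(a\zeta,bS,az)=ab\,\mathcal G(\zeta,S,z).
\end{equation}

By compactness there is $\nu_0>0$ such that $S_0:=\Sigma_0-\nu_0|Du_0|^{p-2}Du_0$ satisfies $S_0\cdot Du_0>0$ on $\bar Q$. The smooth function $G_0(y,z):=\mathcal G(Du_0(y),S_0(y),z)$ vanishes for $|z|\le1/c$. The gradient of a norm is $0$-homogeneous and $\Upsilon''$ has compact support, so
\begin{equation}\label{G0}
|\partial_zG_0|+|z||\partial_{zz}G_0|+|D_y\partial_zG_0|\le c\qquad\text{on }\bar Q\times\R^{N\times n}.
\end{equation}

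Let $S:=\Sigma-\nu_0|Du|^{p-2}Du$, and define
\[
F(x,z):=\frac{\nu_0}p|z|^p+G(x,z),\qquad G(x,z):=\begin{cases}\mathcal G(Du(x),S(x),z)&x\notin\mathcal C,\\0&x\in\mathcal C.\end{cases}
\]
By \eqref{self} and \eqref{G}, for $x\in R_I$ with $|I|=k$ we have
\[
G(x,z)=\Lambda^{kp}\,G_0(y_I(x),\Lambda^{-k}z).
\]
This vanishes unless $\Lambda^k\le c|z|$. Thus, for $z$ in a bounded set, $G$ vanishes in a neighborhood of $\mathcal C$. Hence $G$ is smooth on $Q\times\R^{N\times n}$. Scaling \eqref{G0}, and using $\Lambda^k\le c|z|$, we find
\[
|\partial_zG|+|z||\partial_{zz}G|\le c|z|^{p-1},\qquad|D_x\partial_zG|\le c|z|^{p-1+\sigma}.
\]
The first bound gives Theorem \ref{t4}(ii). As $G$ is convex and nonnegative, \eqref{assF}$_{1,2}$ hold with $\mu=0$. For every $\alpha\in(0,1]$, the two bounds imply
\[
|\partial_zF(x,z)-\partial_zF(x',z)|\le c|z|^{p-1}\min\{1,|z|^\sigma|x-x'|\}\le c|x-x'|^\alpha|z|^{p+\alpha\sigma-1}.
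\]
This is \eqref{assF}$_3$ with $q=p+\alpha\sigma$, so Theorem \ref{t4}(i) holds.

Finally, \eqref{G} gives $\partial_zF(x,Du)=\Sigma$ almost everywhere. Let $w$ be a competitor of finite energy in an open set $U\Subset Q$. Then $w-u$, extended by zero, is a $W^{1,p}$ map with compact support in $Q$. By convexity,
\[
\F(w,U)-\F(u,U)\ge\int_Q\Sigma\cdot D(w-u)\dx=0 .
\]
Hence $u$ is a minimizer, and Theorem \ref{t4} is proved. \qed

\subsection{Step 4: Proof of Corollary \ref{c1}}
The conditions are sufficient by Theorems \ref{t1} and \ref{t2}. Conversely, let $q/p>1+\alpha/n$. Theorem \ref{t4}, with $\sigma=(q-p)/\alpha>p/n$ and $t=q$, gives a minimizer outside $W^{1,q}_{\loc}$. If in addition $q\ge p+\alpha/(1-\gamma)$, then $\sigma\ge1$ and $1-1/\sigma\ge\gamma$. So this minimizer is of class $C^{0,\gamma}$. The same choice of $\sigma$ and $t$, with $N=1$, proves the negative statements in Remark \ref{r1}. \qed

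\end{document}
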